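\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\kk{\mathbf{k}}
\def\one{\mathbf{1}}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\mcB{\mathcal B}
\def\mcC{\mathcal C}
\def\mcE{\mathcal E}
\def\hC{\widehat{\mathcal C}}
\def\fS{\mathfrak S}
\def\bS{\mathbf S}
\def\lra{\longrightarrow}
\def\fin{\mathrm{fin}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Sym{\mathrm{Sym}}
\def\Rep{\mathrm{Rep}}
\def\tr{\mathrm{tr}}

\title{Factorizing state spaces of recognizable evaluations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The universal construction turns an evaluation of closed cobordisms into state spaces, which usually violate Atiyah's factorization axiom. We determine how the axiom fails for every evaluation with finite-dimensional state spaces, on any cobordism category, over an algebraically closed field of characteristic zero. To the evaluation we assign a linearly reductive supergroup $G$, and to each finite family of boundary manifolds a finite-dimensional representation of $G$, the space of connected states. The state space of a disjoint union consists of the $G$-invariants in a direct sum, over set partitions, of tensor products of these representations. The result holds in any rigid symmetric monoidal category with finite-dimensional hom spaces and no negligible morphisms, semisimple or not. If such a category has no nontrivial Schur-finite objects, the invariants of every symmetric algebra in it form a polynomial ring. As an application, the endomorphism spaces of $n$-th tensor powers grow either like $(n!)^{2-2/r}$ for an integer $r$, up to exponential factors, or at least like $(n!)^{2-o(1)}$.
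\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The universal construction~\cite{BHMV,Kh} starts from a multiplicative evaluation $\alpha$ of closed cobordisms and assigns a state space $A_\alpha(N)$ to each boundary manifold $N$. This space is spanned by the cobordisms that bound $N$, modulo the linear combinations that evaluate to zero against every closure. Disjoint union gives injective maps
\begin{equation*}
A_\alpha(N)\otimes A_\alpha(N')\lra A_\alpha(N\sqcup N').
\end{equation*}
Atiyah's factorization axiom asks that they be isomorphisms, and for most $\alpha$ they are not. Call $\alpha$ \emph{recognizable} if all of its state spaces are finite-dimensional. In this paper we describe the failure of the axiom for all recognizable evaluations over an algebraically closed field $\kk$ of characteristic zero.

\vspace{0.07in}

Khovanov, Qi and Rozansky~\cite{KQR} study the construction for thin flat surfaces, where recognizable evaluations correspond to certain rational functions in two variables. Their skein category has a transparent basis: one splits the boundary intervals into blocks and picks a connected surface for each block from a finite list. State spaces are obtained from this category by dividing by negligible morphisms, which may destroy the basis. For instance, if each boundary circle contributes a positive integer factor $s$, the Cayley--Hamilton identity for $s\times s$ matrices becomes a relation between surfaces with different numbers of components. In higher dimensions there is usually no skein category to begin with. One would like to know which relations between disjoint unions of cobordisms a recognizable evaluation can impose.

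\vspace{0.07in}

We prove that all such relations come from the invariant theory of one supergroup. To a recognizable $\alpha$ we assign a linearly reductive affine supergroup scheme $G$. To each non-empty finite family $N_B=(N_i)_{i\in B}$ of boundary manifolds we assign a finite-dimensional representation $P(N_B)$ of $G$, the space of \emph{connected states}. Theorem~\ref{thm_states} gives isomorphisms, compatible with disjoint unions,
\begin{equation}\label{eq_main}
A_\alpha(N_1\sqcup\dots\sqcup N_n)\ \cong\ \Big(\bigoplus_{\pi}\ \bigotimes_{B\in\pi}P(N_B)\Big)^{G},
\end{equation}
where $\pi$ runs over the set partitions of $\{1,\dots,n\}$. There is no assumption on the dimension of the cobordisms, on their decorations, on the growth of state spaces or on semisimplicity. When $G$ is trivial, (\ref{eq_main}) says that the state spaces have a basis of the same shape as the skein basis of~\cite{KQR}.

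\vspace{0.07in}

The natural setting for this result is a rigid symmetric monoidal category with finite-dimensional hom spaces and no nonzero negligible morphisms. Following the terminology of~\cite{KQR,KOK}, we call it \emph{gligible}. Every semisimple symmetric tensor category is an example. Each object $Y$ of a gligible category has a largest Schur-finite direct summand $Y^{\fin}$. Our main result, Theorem~\ref{thm_main}, says that for every object $X$
\begin{equation*}
(\Sym\, X)^{\fin}\cong \Sym\, P,\qquad \Sym\, X\cong \Sym\, P\otimes H
\end{equation*}
for suitable graded objects $P$ and $H$. In particular, suppose that the only Schur-finite objects are sums of copies of the unit. Then the invariants of $\Sym\, X$ form a polynomial ring, and $\Sym\, X$ is free over it. Thus the conclusions of the theorems of Chevalley and Kostant, which hold for few representations of a reductive group, hold for all objects of such a category.

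\vspace{0.07in}

Formula (\ref{eq_main}) restricts the size of state spaces. In Section~\ref{subsec_growth} we show that $\dim\End(X^{\otimes n})$ is either $(n!)^{2-2/r}$ up to exponential factors, for an integer $r\ge 1$, or at least $(n!)^{2-o(1)}$. Every $r$ occurs. The same exponents are familiar from the enumeration of hereditary classes of graphs~\cite{BBW}.

\vspace{0.07in}

To our knowledge, such a description of state spaces was available in two situations. The first is that of exponential growth, where $P(N_B)=0$ for $|B|>1$. There the category consists of representations of a supergroup, by the theorems of Deligne~\cite{D1} and Etingof and Penneys~\cite{EP}; see Schrijver~\cite{Sch} and Whistler~\cite{Wh} for graph parameters. The second consists of individual families, treated by explicit computation. These include Deligne's interpolation categories~\cite{D2}, with Etingof's version of Kostant's theorem in them~\cite{E}, and two-dimensional theories~\cite{KS,KOK}. Meir~\cite{M} studies which evaluations give semisimple categories, and Neyra~\cite{N} classifies them for open-closed surfaces.

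\vspace{0.07in}

The proof has three steps. In Section~\ref{sec_generic} we adjoin infinitely many generic vectors to every object, an idea taken from~\cite{D1}. The symmetric algebra then becomes a polynomial ring, by the derivation criterion of Erman, Sam and Snowden~\cite{ESS}. Its generators depend on the generic vectors, and the problem is to descend them. The infinite symmetric group permutes the generic vectors and acts semilinearly, as in~\cite{NS}. In Section~\ref{sec_action} we prove a vanishing theorem for extensions of such representations, and show that the finite-dimensional ones come from Schur-finite objects. The vanishing theorem is a relative of the results of Wagner~\cite{Wa} and of Kazhdan and Polishchuk~\cite{KP} on almost invariant subspaces and operators. Section~\ref{sec_factor} carries out the descent by induction on the degree.

We compute $G$ and $P$ only in a few examples. Positive characteristic and non-recognizable evaluations are not treated.

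\section{Gligible categories and generic vectors}\label{sec_generic}

\subsection{Gligible categories}

Let $\mcC$ be an essentially small $\kk$-linear rigid symmetric monoidal category, additive and idempotent-complete, with $\End(\one)=\kk$. We call $\mcC$ \emph{gligible} if its hom spaces are finite-dimensional and the pairings
\begin{equation}\label{eq_pairing}
\Hom(Y,Z)\otimes\Hom(Z,Y)\lra\kk,\qquad f\otimes g\longmapsto \tr(gf)
\end{equation}
are perfect. The Krull--Schmidt theorem holds in $\mcC$. An object is \emph{Schur-finite} if some Schur functor annihilates it.

\vspace{0.1in}

{\it Categories from evaluations.}
Let $\mcB$ be an essentially small rigid symmetric monoidal category with product $\sqcup$ and unit $\emptyset$. It may be a category of cobordisms of any dimension, with corners or defects, or a category of graphs with legs. An \emph{evaluation} is a homomorphism $\alpha$ from the monoid $\End_{\mcB}(\emptyset)$ to the multiplicative monoid of $\kk$. Closing up an endomorphism and applying $\alpha$ defines a trace on the linearization of $\mcB$. Divide by the kernels of the pairings (\ref{eq_pairing}) and pass to the additive Karoubi closure. We denote the resulting category by $\mcC_\alpha$, so that
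\begin{equation*}
A_\alpha(N)=\Hom_{\mcC_\alpha}(\one,N).
\end{equation*}
It is gligible exactly when $\alpha$ is recognizable. For thin flat surfaces it is the category $\underline{\mathrm{DTFS}}_{\,\alpha}$ of~\cite{KQR}.

\vspace{0.1in}

{\it Presheaves.}
Fix a gligible category $\mcC$. To accommodate infinite sums and quotients we embed it into the abelian category $\hC$ of $\kk$-linear presheaves on $\mcC$, with the Day tensor product. This product is right exact. For $M\in\hC$ and $Y\in\mcC$ put
\begin{equation*}
M[Y]:=\Hom(\one,Y\otimes M)=\Hom(Y^*,M).
\end{equation*}
This space depends exactly on $M$ and commutes with colimits. The space $(M\otimes M')[Y]$ is spanned by the images of $M[Z]\otimes M'[Z']$ under morphisms $Z\otimes Z'\to Y$.

\begin{lemma}\label{lem_basic}
\begin{enumerate}
\item A tensor product of nonzero morphisms in $\mcC$ is nonzero.
\item Every monomorphism in $\mcC$ splits.
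\item Given a nonzero $a:Y\to M$, with $Y\in\mcC$ and $M\in\hC$, there is $\lambda:M\to Y$ with $\lambda a\ne 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds since the trace is multiplicative. If $f:Y\to Z$ is a monomorphism, then $\End(Y)\to\Hom(Y,Z)$ is injective. Its transpose $g\mapsto gf$ is onto $\End(Y)$, which gives (2). For (3), choose a linear form $\epsilon$ on $\Hom(Y,M)$ with $\epsilon(a)\ne0$. For $b:Z\to M$ define $\lambda b:Z\to Y$ by requiring $\tr((\lambda b)g)=\epsilon(bg)$ for all $g:Y\to Z$. This is natural in $Z$, so it defines $\lambda$, and $\tr(\lambda a)\neq 0$.
\end{proof}

{\it The odd line.}
The category $\mcC\boxtimes\mathrm{sVec}$, whose objects are formal sums $Y_0\oplus\Pi Y_1$, is gligible. It contains $\mcC$ as a full subcategory closed under summands. We may therefore assume in all proofs that $\mcC$ contains an object $\Pi$ with $\Pi\otimes\Pi\cong\one$ on which the symmetry is $-1$. We write $\Pi Y=\Pi\otimes Y$.

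\subsection{The algebra of generic vectors}

Let $B$ be a commutative algebra in $\hC$. We call the elements of the spaces $B[Y]$ \emph{vectors} of $B$. The product of $a\in B[Y]$ and $a'\in B[Y']$ lies in $B[Y\otimes Y']$, and we can contract it when $Y'=Y^*$. The power $a^n\in B[Y^{\otimes n}]$ is $S_n$-invariant, so we also view it in $B[\Sym^nY]$. A vector is \emph{nilpotent} if one of its powers vanishes. Nilpotent vectors form an ideal. We call $B\neq 0$ a \emph{domain} if products of nonzero vectors are nonzero.

Let $W$ be the direct sum of the objects of $\mcC$, one from each isomorphism class. Put
\begin{equation*}
R:=\Sym\Big(\bigoplus_{i\in\N}W\Big),\qquad \N=\{0,1,2,\dots\}.
\end{equation*}
For finite $J\subset\N$ let $R_J$ be the subalgebra generated by the copies of $W$ indexed by $J$. Let $D$ be the quotient of $R$ by the ideal of nilpotent vectors.

\begin{prop} $D$ is a domain.
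\end{prop}

\begin{proof}
Let $a,b$ be non-nilpotent vectors of $R$. Since $R$ is a direct sum of objects of $\mcC$, Lemma~\ref{lem_basic}(1) shows that the vector $c=(a\otimes1)(1\otimes b)$ of $R\otimes R$ is not nilpotent. Choose an ideal $\mathfrak p$ maximal among those containing no power of $c$. Any two strictly larger ideals contain powers of $c$, and so does their product. Hence $B=(R\otimes R)/\mathfrak p$ is a domain. Comparing leading coefficients shows that $B\otimes\kk[s]$ is a domain as well.

Map $R$ to $B\otimes\kk[s]$ by $w\mapsto s(w\otimes1)+(1-s)(1\otimes w)$ on generators. The image of $a$ is nonzero at $s=1$, and the image of $b$ is nonzero at $s=0$. So the image of $ab$ is not nilpotent.
\end{proof}

Let $K$ be the field of fractions of $D[\one]$ and $L=K\otimes_{D[\one]}D$. Define a super vector space over $K$ by
\begin{equation*}
\Phi(Y):=L[Y]\oplus L[\Pi Y].
\end{equation*}
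An element of $L[\Pi]$ has square zero, so $\Phi(\one)=K$. Multiplication in $L$ makes $\Phi$ an additive lax symmetric monoidal functor. From now on dimensions and tensor products of the spaces $\Phi(Y)$ are taken over $K$, and the usual sign rule is understood.

Let $\fS$ be the group of finitely supported permutations of $\N$, and $\fS_J$ the pointwise stabilizer of a finite set $J$. The group $\fS$ acts on $L$, hence on $K$ and semilinearly on $\Phi(Y)$. Each element of $\Phi(Y)$ is fixed by some $\fS_J$.

The injections $i\mapsto 2i$ and $i\mapsto 2i+1$ agree on each finite set with elements of $\fS$. They therefore induce two endomorphisms of $L$, whose product is a homomorphism $\mu:L\otimes L\to L$.

\begin{lemma}\label{lem_nil} Every vector in the kernel of $\mu$ is nilpotent.
\end{lemma}

\begin{proof}
After multiplication by an invertible scalar, the vector lifts to $R\otimes R$. The two injections identify $R\otimes R$ with $R$, and the kernel of $R\to L$ consists of nilpotent vectors.
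\end{proof}

The next proposition says that there are enough vectors. It refines an argument of Deligne~\cite{D1}.

\begin{prop}\label{prop_enough}
For any nonzero $z\in\Phi(Y_1\otimes\dots\otimes Y_n)$ there are homogeneous $\xi_i\in\Phi(Y_i^*)$ such that the contraction of $z$ with $\xi_1\otimes\dots\otimes\xi_n$ is nonzero.
\end{prop}

\begin{proof}
It is enough to treat $n=2$. The case $n=1$ follows by taking $Y_2=\one$, and larger $n$ by contracting one factor at a time. Pass to a homogeneous component, replace $Y_2$ by $\Pi Y_2$ if necessary, and clear denominators. Then $z$ is the image of a non-nilpotent $f\in R_J[Y_1\otimes Y_2]$.

Identify $Y_1$ and $Y_2$ with summands of two copies of $W$ indexed outside $J$. The inclusions $Y_i\to R$ are vectors $\xi_i\in R[Y_i^*]$. Let $h_0\in R[\one]$ be the contraction of $f$ with them. Using $\Pi Y_1$ and $\Pi Y_2$ instead gives odd vectors $\xi_i$ and a contraction $h_1\in R[\one]$. We must show that $h_0$ and $h_1$ are not both nilpotent. Suppose that $h_0^j=h_1^j=0$.

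The vector $f^q\in R_J[Y_1^{\otimes q}\otimes Y_2^{\otimes q}]$ is fixed by the diagonal action of $S_q$. Hence its annihilator $I_q\subset\kk[S_q]$, for the action on $Y_1^{\otimes q}$, is a two-sided ideal. The object $\Sym^jY_1\otimes\Sym^jY_2\otimes R_J$ is a summand of $R$, so $h_0^j=0$ says that $I_j$ contains the symmetrizer. Likewise $h_1^j=0$ says that it contains the antisymmetrizer. Then $I_{j^2}$ contains both of these elements. Every partition of $j^2$ has a row or a column of length at least $j$, so $I_{j^2}=\kk[S_{j^2}]$. This makes $f$ nilpotent, a contradiction.
\end{proof}

\begin{cor}\label{cor_phi}
\begin{enumerate}
\item The functor $\Phi$ is faithful.
\item The map $\Phi(Y)\otimes\Phi(Y')\to\Phi(Y\otimes Y')$ is injective.
\item Let $F\subset\Phi(Y)$ be a finite-dimensional graded subspace and $z\in\Phi(Y\otimes Y_1\otimes\dots\otimes Y_n)$. If all contractions of $z$ with $\xi_1\otimes\dots\otimes\xi_n$, $\xi_i\in\Phi(Y_i^*)$, lie in $F$, then $z\in F\otimes\Phi(Y_1\otimes\dots\otimes Y_n)$.
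\end{enumerate}
\end{cor}

\begin{proof}
A nonzero $f:Y\to Y'$ is a non-nilpotent vector in $R[Y'\otimes Y^*]$, by Lemma~\ref{lem_basic}(1). Proposition~\ref{prop_enough} then gives $\Phi(f)\ne0$.

By the same proposition, the pairing between $\Phi(Y)$ and $\Phi(Y^*)$ is nondegenerate. So a homogeneous basis of $F$ has a dual family in $\Phi(Y^*)$, which proves (2). The two families define an $L$-linear idempotent $p\in F\otimes\Phi(Y^*)$ of $Y\otimes L$ that projects $\Phi(Y)$ onto $F$. In (3), all contractions of $(1-p)z$ vanish. Hence $z=pz$.
\end{proof}

\subsection{The finite part of an object}

Let $\mcE\subset\mcC$ be the full subcategory of Schur-finite objects.

\begin{prop}\label{prop_fin}
\begin{enumerate}
\item An object $E$ is Schur-finite iff $\Phi(E)$ is finite-dimensional. In this case $\Phi(E)\otimes\Phi(Y)=\Phi(E\otimes Y)$ for all $Y$.
\item If $f:Z\to Y$ is nonzero and $\Phi(f)$ has finite rank, then $Y$ has a nonzero Schur-finite summand.
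\item $\mcE$ is a semisimple tensor subcategory. Each object has a functorial decomposition $Y=Y^{\fin}\oplus Y^{\infty}$, where $Y^{\fin}\in\mcE$ and there are no nonzero morphisms between $Y^\infty$ and objects of $\mcE$. For $E\in\mcE$ we have $(E\otimes Y)^{\fin}=E\otimes Y^{\fin}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\Phi(E)$ is finite-dimensional, the equality in (1) follows from Corollary~\ref{cor_phi}. It gives $\Phi(S_\nu E)=S_\nu\Phi(E)$, which vanishes for a large rectangle $\nu$, and $\Phi$ is faithful. If $\Phi(E)$ is infinite-dimensional, then $0\neq S_\nu\Phi(E)\subset\Phi(S_\nu E)$ for all $\nu$.

Let $x\in\End(Y)$ be such that $\Phi(x)$ has finite rank. By Corollary~\ref{cor_phi}(3), $x$ lies in $\Phi(Y)\otimes\Phi(Y^*)$. So $\tr(x)$ is the supertrace of $\Phi(x)$, and it vanishes if $x$ is nilpotent.

For (2), choose $g$ such that $x=fg$ has nonzero trace. Then $x$ is not nilpotent, and $x\kk[x]$ contains a nonzero idempotent $e$. The operator $\Phi(e)$ has finite rank, so the image of $e$ is Schur-finite.

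By (1) and nondegeneracy of the pairing, $\mcE$ is closed under sums, summands, tensor products and duals. For $E\in\mcE$ the radical of $\End(E)$ is in the kernel of the trace form, so it is zero. Thus $\mcE$ is semisimple. Decompose $Y$ into indecomposables, and let $Y^\infty$ be the sum of those outside $\mcE$. Then $\Hom(E,Y^\infty)=0$ by (2), and $\Hom(Y^\infty,E)=0$ by (\ref{eq_pairing}). Finally, $\Hom(E',E\otimes Y^\infty)=\Hom(E^*\otimes E',Y^\infty)=0$ for $E'\in\mcE$.
\end{proof}

\subsection{A large polynomial ring}

For $X\in\mcC$ consider the graded supercommutative $K$-algebra
\begin{equation*}
\bS(X):=\bigoplus_{d\ge0}\Phi(\Sym^dX).
\end{equation*}
Write $\bS_+$ for its ideal of elements of positive degree. The following is the super version of~\cite[Theorem 2.2]{ESS}, and we adapt the proof given there.

\begin{prop}\label{prop_free}
Let $Q$ be a complement to $\bS_+^2$ in $\bS_+$, graded by degree and parity. Then $\psi:\Sym\,Q\to\bS(X)$ is an isomorphism, where $\Sym\,Q$ is the free supercommutative algebra on $Q$.
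\end{prop}

\begin{proof}
Contraction with a homogeneous $\xi\in\Phi(X^*)$ defines a derivation $\partial_\xi$ of $\bS(X)$ of degree $-1$. By Proposition~\ref{prop_enough}, an element of positive degree killed by all $\partial_\xi$ is zero. The map $\psi$ is onto, so we can lift each $\partial_\xi$ to a derivation $\partial'_\xi$ of $\Sym\,Q$ of degree $-1$.

Let $z$ be a nonzero homogeneous element of $\ker\psi$, of the least possible degree $d$. Then $\partial'_\xi z=0$ for all $\xi$. Let $e$ be the largest degree of a generator that occurs in $z$, and write
\begin{equation*}
z=z_0+\dots+z_s,\qquad z_j\in\Sym(Q_{<e})\otimes\Sym^j(Q_e),\quad z_s\ne0,\quad s\ge1 .
\end{equation*}
The derivations $\partial'_\xi$ take $Q_{\le e}$ into $\Sym(Q_{<e})$. Hence they kill the coefficients of $z_s$ in $\Sym(Q_{<e})$. These coefficients have degree less than $d$, where $\psi$ is injective, so they are constants. Thus $z_s\in\Sym^s(Q_e)$.

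Let $x^\beta$ run over a basis of $\Sym^{s-1}(Q_e)$. Write $z_{s-1}=\sum c_\beta x^\beta$, and let $\sum q_\beta\otimes x^\beta$ be the polarization of $z_s$ in $Q_e\otimes\Sym^{s-1}(Q_e)$. The polarization is nonzero. The coefficient of $x^\beta$ in $\partial'_\xi z$ is $\partial'_\xi(q_\beta+c_\beta)$, so $\psi(q_\beta+c_\beta)=0$. But $c_\beta$ has degree $e$ and is a polynomial in generators of lower degree. Therefore $q_\beta\in Q\cap\bS_+^2=0$ for all $\beta$, a contradiction.
\end{proof}

\section{The action of the infinite symmetric group}\label{sec_action}

\subsection{Diffuse modules}

By a \emph{module} we mean a $K$-vector space with a semilinear action of $\fS$ in which each element is fixed by some $\fS_J$. Modules form an abelian category closed under tensor products. A finite-dimensional subspace of a module is \emph{supported on} a finite set $J$ if it is stable under $\fS_J$. Such a set always exists. We will use that $\fS_J$ and $\fS_{J'}$ generate $\fS_{J\cap J'}$.

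Call a module \emph{diffuse} if it has no nonzero finite-dimensional submodules. Submodules and extensions of diffuse modules are diffuse. If $M$ is diffuse, so is $M\otimes N$ for any $N$. Indeed, for a finite-dimensional submodule $F\subset M\otimes N$, the smallest subspace $M'$ with $F\subset M'\otimes N$ is a finite-dimensional submodule of $M$.

\begin{lemma}\label{lem_core}
Let $I,J$ be disjoint finite sets and $U$ a finite-dimensional subspace of a module $M$, supported on $I\cup J$. There is a finite-dimensional subspace $C$, supported on $J$, such that
\begin{equation*}
gU\cap V\subset C
\end{equation*}
whenever $g\in\fS_J$ and $V$ is a finite-dimensional subspace supported on a set disjoint from $g(I)$.
\end{lemma}

\begin{proof}
For such $g$ and $V$ put $m(V)=\dim(gU\cap V)$. The subspace $gU$ depends only on the restriction of $g$ to $I$. If $V$ is supported on $J'$, then $\fS_{J\cup J'}$ is transitive on the injections of $I$ into the complement of $J\cup J'$. It follows that $m(V)$ depends only on $V$. The function $m$ is monotone, $\fS_J$-invariant and bounded by $\dim U$.

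Suppose that $m$ attains its maximum at $V$ and at $V'$. When $g(I)$ avoids both supports, we have $gU\cap V=gU\cap(V+V')=gU\cap V'$. So $m$ attains its maximum at $V\cap V'$ too. Let $C$ be the smallest subspace at which the maximum is attained. It is stable under $\fS_J$. For $g$ and $V$ as in the statement, comparing dimensions gives $gU\cap(V+C)=gU\cap C$.
\end{proof}

Taking $J=\emptyset$, we see that \emph{in a diffuse module, subspaces with disjoint supports intersect trivially.}

\begin{prop}\label{prop_ext}
If $M,N$ are diffuse modules and $F$ is a finite-dimensional module, then $\Ext^1(F,M\otimes N)=0$.
\end{prop}

\begin{proof}
Replacing $M$ by $F^*\otimes M$, we may assume that $F=K$. Consider an extension of $K$ by $M\otimes N$ and a lift $e_1$ of $1\in K$, fixed by $\fS_{I_1}$. We need a lift fixed by $\fS$.

Translate $(I_1,e_1)$ by elements of $\fS$ to get $(I_i,e_i)$, $1\le i\le4$, with the sets $I_i$ pairwise disjoint. Put $c_{ij}=e_i-e_j\in M\otimes N$. Let $U_{ij}\subset M$ and $V_{ij}\subset N$ be the smallest subspaces with $c_{ij}\in U_{ij}\otimes V_{ij}$. They are supported on $I_i\cup I_j$. For fixed $i$, the elements $c_{ij}$ with $j\neq i$ are translates of each other under $\fS_{I_i}$. Lemma~\ref{lem_core} with $J=I_i$, applied to $U_{ij}$ and to $V_{ij}$, gives subspaces $C_i\subset M$ and $D_i\subset N$ supported on $I_i$. We claim that
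\begin{equation}\label{eq_cij}
c_{ij}\in(C_i+C_j)\otimes(D_i+D_j).
\end{equation}

Take $(i,j)=(1,2)$ and put $D'=D_1+D_2$. By the lemma,
\begin{equation*}
V_{13}\cap(V_{12}+D')\subset D_1,\qquad V_{24}\cap(V_{12}+V_{13}+D')\subset D_2 .
\end{equation*}
So the images of $V_{12},V_{13},V_{24}$ in $N/D'$ are independent. Choose a linear map $q:N\to N/D'$ that is the projection on $V_{12}$ and kills $V_{13}$ and $V_{24}$. Since $M$ is diffuse, $U_{12}\cap U_{34}=0$. Choose a linear map $p:M\to M$ that is the identity on $U_{12}$ and kills $U_{34}$. Applying $p\otimes q$ to
\begin{equation*}
c_{12}=c_{13}+c_{34}-c_{24}
\end{equation*}
shows that $c_{12}\in M\otimes D'$. Exchanging the roles of $M$ and $N$ gives $c_{12}\in(C_1+C_2)\otimes N$. This proves (\ref{eq_cij}) for $(1,2)$, and the other pairs are the same.

The sums $C_1+C_2+C_3$ and $D_1+D_2+D_3$ are direct, because the supports are disjoint. Compare components in $c_{12}+c_{23}=c_{13}$. The components of $c_{12}$ in $C_1\otimes D_2$ and $C_2\otimes D_1$ vanish, so $c_{12}=b_1-b_2$ with $b_i\in C_i\otimes D_i$. The element $b_1$ is also a component of $c_{13}$. It is therefore fixed by $\fS_{I_1\cup I_2}$ and $\fS_{I_1\cup I_3}$, hence by $\fS_{I_1}$. Likewise $b_2$ is fixed by $\fS_{I_2}$. Now $e_1-b_1=e_2-b_2$ is fixed by $\fS_{I_1}$ and $\fS_{I_2}$, which generate $\fS$.
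\end{proof}

\subsection{Finite-dimensional submodules of \texorpdfstring{$\Phi(Y)$}{Phi(Y)}}

The action of $\fS$ does not see nilpotent vectors, which we discarded in passing from $R$ to $L$. The next proposition shows that only finitely many directions are lost in this way. The use of three copies of $L$ is modelled on the proof of Cartier's theorem on group schemes in characteristic zero.

\begin{prop}\label{prop_diffuse}
If $Y^{\fin}=0$, then $\Phi(Y)$ is diffuse.
\end{prop}

\begin{proof}
Let $F\subset\Phi(Y)$ be a nonzero finite-dimensional submodule. Projecting to one parity, and replacing $Y$ by $\Pi Y$ if necessary, we may assume that $F$ is even. We construct a morphism to which Proposition~\ref{prop_fin}(2) applies.

\vspace{0.07in}

{\it Two copies of $F$.}
Write a basis of $F$ as a row $y$ of length $a$, and a dual family in $L[Y^*]$ as a column $\eta$, so that $\eta y=1$. We view such rows as vectors in $H=Y^{\oplus a}$. Let $T=L\otimes L$, and denote by $y_i,\eta_i$ the copies of $y,\eta$ in the $i$-th factor. Put
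\begin{equation*}
g=\eta_2y_1\in\mathrm{Mat}_a(T[\one]),\qquad v=y_1-y_2g\in T[H].
\end{equation*}
Both $\mu(y_1)$ and $\mu(y_2)$ are bases of $F$, so $\mu(v)=0$. By Lemma~\ref{lem_nil}, $v$ is nilpotent. Since $\eta_1y_2g=1-\eta_1v$, the matrix $g$ is invertible. The vector $u=vg^{-1}$ is nilpotent and satisfies
\begin{equation}\label{eq_u}
y_1=(y_2+u)g,\qquad \eta_2u=0.
\end{equation}

{\it Functionals.}
For a commutative algebra $B$, call a vector of $L\otimes B$ \emph{null} if it is killed by $\lambda\otimes1$ for all morphisms $\lambda:L\to Z$ with $Z\in\mcC$. Multiplication by an element of $L[Z']$, followed by $\lambda$, is a morphism $L\to Z'\otimes Z$ of the same kind. Hence null vectors form an ideal. Homomorphisms $B\to B'$ preserve them.

Let $\Lambda$ be the super vector space over $K$ of morphisms $L\to L$ and $L\to\Pi L$ that factor through an object of $\mcC$. These are the composites $\zeta\lambda$, with $\lambda:L\to Z$ and homogeneous $\zeta\in\Phi(Z^*)$. Extend each $\ell\in\Lambda$ to $T$, linearly over the second factor. Then $\ell(z)\in\Phi(Y')$ for $z\in T[Y']$. By Proposition~\ref{prop_enough}, $z$ is null iff $\ell(z)=0$ for all $\ell\in\Lambda$. As above, for $t$ in $T[\one]$ or $T[\Pi]$ the functional $\ell\cdot t:z\mapsto\ell(tz)$ is again in $\Lambda$.

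The unit of $T$ is not null, by Lemma~\ref{lem_basic}(3). Let $m\ge1$ be the least integer such that $u^m$ is null. The subspaces
\begin{equation*}
\Lambda_j=\{\ell\in\Lambda : \ell(u^i)=0\text{ for all }i>j\}
\end{equation*}
satisfy $\Lambda_0\subset\Lambda_1\subset\cdots$ and $\Lambda_{m-1}=\Lambda$.

\vspace{0.07in}

{\it Three copies of $F$.}
In $L\otimes L\otimes L$ let $u_{ij}$ and $g_{ij}$ be the copies of $u$ and $g$ in the factors $(i,j)$. By (\ref{eq_u}),
\begin{equation*}
y_2+u_{12}=(y_2+u_{32})h+u_{13}h',\qquad h'=g_{13}g_{12}^{-1},\quad h=g_{32}h'.
\end{equation*}
Applying $\eta_2$ gives $h=1-\eta_2u_{13}h'$, and so
\begin{equation*}
u_{12}-u_{32}=\big(1-(y_2+u_{32})\eta_2\big)\,u_{13}\,h'.
\end{equation*}
The vector $u_{13}^m$ of $L\otimes(L\otimes L)$ is null. Hence so is $(u_{12}-u_{32})^m$. Apply homogeneous $\ell,\ell'\in\Lambda$ to the first and third factors. We get the identity
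\begin{equation}\label{eq_binom}
\sum_{j=0}^m(-1)^j\binom mj\,\ell(u^j)\,\ell'(u^{m-j})=0\qquad\text{in }\bS(H).
\end{equation}
Choose $\ell'$ with $\Omega=\ell'(u^{m-1})\ne0$. For $\ell\in\Lambda_1$ the identity (\ref{eq_binom}) reduces to $\ell(u)\,\Omega=0$. So the graded subspace
\begin{equation*}
V=\{\ell(u):\ell\in\Lambda_1\}\subset\Phi(H)
\end{equation*}
annihilates $\Omega$. By Proposition~\ref{prop_free} the algebra $\bS(H)$ is free. A nonzero even element of degree one is then not a zero divisor, and an element killed by independent odd elements of degree one is divisible by their product. Therefore $\dim V\le m-1$.

\vspace{0.07in}

{\it A morphism of finite rank.}
Let $\ell\in\Lambda_j$ with $j\ge1$, and let $\xi_1,\dots,\xi_{j-1}\in\Phi(H^*)$ be homogeneous, placed in the second factor of $T$. The functional $\ell\cdot\langle\xi_1,u\rangle\cdots\langle\xi_{j-1},u\rangle$ lies in $\Lambda_1$. Up to sign, its value on $u$ is the contraction of $\ell(u^j)$ with $\xi_1,\dots,\xi_{j-1}$. By Corollary~\ref{cor_phi}(3) and the symmetry of $u^j$, we get $\ell(u^j)\in V^{\otimes j}$. Thus $\Lambda_j/\Lambda_{j-1}$ embeds in $V^{\otimes j}$, and $\Lambda/\Lambda_0$ is finite-dimensional.

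It follows that the vectors $\ell(u)$, $\ell\in\Lambda$, span a finite-dimensional space. Let $F'\subset\Phi(Y)$ be spanned by $F$ and by the $a$ components of these vectors. By (\ref{eq_u}), applied with the functionals $\ell\cdot t$ for the entries $t$ of $g$, all components of $\ell(y_1)$ lie in $F'$.

View the first basis vector of $F$ as a morphism $Y^*\to L$. By Lemma~\ref{lem_basic}(3), its composite with some $\lambda:L\to Z$ is nonzero. Let $f:Z^*\to Y$ be dual to this composite. For homogeneous $\zeta\in\Phi(Z^*)$, the vector $\Phi(f)\zeta$ is, up to sign, the first component of $\ell(y_1)$ for $\ell=\zeta\lambda$. So the image of $\Phi(f)$ lies in $F'$. Proposition~\ref{prop_fin}(2) now gives $Y^{\fin}\ne0$.
\end{proof}

\section{Factorization}\label{sec_factor}

\subsection{Symmetric algebras and their finite parts}

Let $X$ be an object of a gligible category $\mcC$, and $S=\Sym\,X$. Taking finite parts in each degree gives a subalgebra $S^{\fin}$. Its graded pieces lie in the semisimple category $\mcE$. So we can choose a graded complement $P=\bigoplus_{d\ge1}P_d$ to $(S^{\fin}_+)^2$ in $S^{\fin}_+$. It generates $S^{\fin}$.

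\begin{theorem}\label{thm_main}
For any such $P$, the homomorphism $\Sym\,P\to S^{\fin}$ is an isomorphism. Moreover, there is a graded summand $H\subset S$, with $H_0=\one$ and $H_d^{\fin}=0$ for $d>0$, such that multiplication
\begin{equation*}
\Sym\,P\otimes H\lra S
\end{equation*}
is an isomorphism.
\end{theorem}

\begin{proof}
Write $\bS=\bS(X)$ and $Q_d=(\bS_+/\bS_+^2)_d$. Put $H_0=\one$. We construct $H_d$ and prove the following statements by induction on $d\ge1$.
\begin{enumerate}
\item[(a)] Multiplication $\bigoplus_e(\Sym\,P)_e\otimes H_{d-e}\to S_d$ is an isomorphism, and $H_d^{\fin}=0$.
\item[(b)] The map $\Phi(P_d)\to Q_d$ is injective.
\item[(c)] Its cokernel $\overline Q_d$ is diffuse.
\end{enumerate}
The theorem follows from (a), the first assertion by taking finite parts. Assume that (a)--(c) hold in degrees less than $d$.

\vspace{0.07in}

{\it Splitting off the known generators.}
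By (b) and Proposition~\ref{prop_free}, the space $\Phi(P_{<d})$ is part of a space of free generators of $\bS$. Thus $\bS$ is a free module over
\begin{equation*}
\mathbf B=\Sym\,\Phi(P_{<d})=\Phi(\Sym\,P_{<d}),
\end{equation*}
and $\overline\bS=\bS/\mathbf B_+\bS$ is a free supercommutative algebra. By (a), $\Phi(H_j)$ maps isomorphically onto $\overline\bS_j$ for $j<d$. Consider the multiplication morphism
\begin{equation*}
J_d:=\bigoplus_{e>0}(\Sym\,P_{<d})_e\otimes H_{d-e}\lra S_d .
\end{equation*}
By Proposition~\ref{prop_fin}(1) and freeness over $\mathbf B$, the functor $\Phi$ takes it to an injection with image $(\mathbf B_+\bS)_d$. Since $\Phi$ is faithful, the morphism is a monomorphism. It splits by Lemma~\ref{lem_basic}(2).

By (a) and Proposition~\ref{prop_fin}(3), $J_d^{\fin}=(\Sym\,P_{<d})_d$. The image of this object is the degree $d$ part of $(S_+^{\fin})^2$, to which $P_d$ is a complement in $S_d^{\fin}$. Choose a complement $H_d$ to $J_d^\infty$ in $S_d^\infty$. Then
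\begin{equation*}
S_d=J_d\oplus P_d\oplus H_d,\qquad H_d^{\fin}=0,
\end{equation*}
which is (a). It also identifies $\overline\bS_d$ with $\Phi(P_d)\oplus\Phi(H_d)$.

\vspace{0.07in}

{\it Decomposable elements.}
Put $\Delta=(\overline\bS_+^2)_d$. We have an exact sequence of modules
\begin{equation}\label{eq_seq}
0\lra\Delta\lra\Phi(P_d)\oplus\Phi(H_d)\lra Q_d\lra0 .
\end{equation}
Filter $\Delta$ by the powers of $\overline\bS_+$. Since $\overline\bS$ is free, the quotients are the degree $d$ parts of $\Sym^jM$ for $2\le j\le d$, where
\begin{equation*}
M=\overline Q_1\oplus\dots\oplus\overline Q_{d-1}.
\end{equation*}
The module $M$ is diffuse by (c). Each quotient is a direct summand of $M\otimes M^{\otimes(j-1)}$, a product of two diffuse modules. Hence $\Delta$ is diffuse, and Proposition~\ref{prop_ext} gives $\Ext^1(F,\Delta)=0$ for every finite-dimensional module $F$.

The kernel of $\Phi(P_d)\to Q_d$ is a finite-dimensional submodule of $\Delta$, so it is zero. This proves (b).

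To prove (c), take a finite-dimensional submodule of $\overline Q_d$. Its preimage $F\subset Q_d$ is finite-dimensional. Since $\Ext^1(F,\Delta)=0$, it lifts to a submodule of the middle term of (\ref{eq_seq}). The module $\Phi(H_d)$ is diffuse by Proposition~\ref{prop_diffuse}, so the lift lies in $\Phi(P_d)$. Therefore $F$ has zero image in $\overline Q_d$.
\end{proof}

\begin{cor}
The following properties of a gligible category $\mcC$ are equivalent.
\begin{enumerate}
\item Every Schur-finite object is a direct sum of copies of $\one$.
\item For every object $X$, the algebra $\Hom(\one,\Sym\,X)$ is a polynomial ring on homogeneous generators.
\end{enumerate}
When they hold, $\Sym\,X$ is a free module over this ring.
\end{cor}

\begin{proof}
If (1) holds, then $P$ is a sum of copies of $\one$, and Theorem~\ref{thm_main} gives the other assertions.

Assume (2), and let $E\not\cong\one$ be a simple Schur-finite object. Take $X=(E\oplus E^*)^{\oplus n}$. There are no invariants of degree one. So the $n^2$ coevaluation morphisms, which are linearly independent invariants of degree two, are algebraically independent. Their products give $n!$ independent elements of $\End(E^{\otimes n})$. For large $n$ this contradicts the bound $\dim\End(E^{\otimes n})\le(\dim\Phi(E))^{2n}$.
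\end{proof}

\subsection{Connected states}

Let $X_B=(X_i)_{i\in B}$ be a non-empty finite family of objects of $\mcC$. For each splitting $B=B'\sqcup B''$ into non-empty subsets there is an inclusion
\begin{equation*}
\Big(\bigotimes_{i\in B'}X_i\Big)^{\fin}\otimes\Big(\bigotimes_{i\in B''}X_i\Big)^{\fin}\lra\Big(\bigotimes_{i\in B}X_i\Big)^{\fin}.
\end{equation*}
Let $P(X_B)\in\mcE$ be a complement to the sum of their images. By averaging, we can choose these complements compatibly with reindexing of families. We call $P(X_B)$ the \emph{connected part} of the family.

\begin{cor}\label{cor_partitions}
For any objects $X_1,\dots,X_n$, multiplication is an isomorphism
\begin{equation*}
\bigoplus_\pi\ \bigotimes_{B\in\pi}P(X_B)\ \lra\ (X_1\otimes\dots\otimes X_n)^{\fin},
\end{equation*}
where $\pi$ runs over the set partitions of $\{1,\dots,n\}$.
\end{cor}

\begin{proof}
The algebra $\Sym(X_1\oplus\dots\oplus X_n)$ is graded by $\N^n$. Choose $P$ in Theorem~\ref{thm_main} to be multigraded, and equal to $P(X_B)$ in the degree given by the indicator function of $B$. Take the part of degree $(1,\dots,1)$.
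\end{proof}

We now use Deligne's theorem~\cite[Th\'eor\`eme 0.6]{D1}, see~\cite{C} for categories that are not finitely generated. It says that a symmetric tensor category over $\kk$ in which all objects are Schur-finite is equivalent to $\Rep(G,z)$. Here $G$ is an affine supergroup scheme, $z\in G(\kk)$ satisfies $z^2=1$ and induces the parity automorphism of $G$, and $\Rep(G,z)$ consists of the finite-dimensional representations on which $z$ acts by parity. We apply this to $\mcE$. The supergroup is linearly reductive, since $\mcE$ is semisimple.

\begin{theorem}\label{thm_states}
Let $\alpha$ be a recognizable evaluation on a rigid symmetric monoidal category $\mcB$. Let $\Rep(G,z)$ be the category of Schur-finite objects of $\mcC_\alpha$. For all objects $N_1,\dots,N_n$ of $\mcB$ there is an isomorphism
\begin{equation*}
A_\alpha(N_1\sqcup\dots\sqcup N_n)\ \cong\ \Big(\bigoplus_{\pi}\ \bigotimes_{B\in\pi}P(N_B)\Big)^{G}.
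\end{equation*}
Under these isomorphisms, disjoint union of states corresponds to the tensor product of invariants and the union of partitions.
\end{theorem}

\begin{proof}
We have $A_\alpha(N)=\Hom(\one,N^{\fin})=(N^{\fin})^G$. Apply Corollary~\ref{cor_partitions}.
\end{proof}

By duality, the theorem describes all hom spaces of $\mcC_\alpha$. For two manifolds it reads
\begin{equation*}
A_\alpha(N\sqcup N')\cong\big(P(N)\otimes P(N')\big)^G\oplus P(N,N')^G,\qquad A_\alpha(N)=P(N)^G .
\end{equation*}
So Atiyah's axiom fails for two reasons. Non-invariant states on $N$ and $N'$ may combine into an invariant state, and there may be states that connect $N$ to $N'$.

\vspace{0.07in}

\emph{Remark:} The group $G$ is exactly the obstruction to a basis of set partitions. Suppose that $\mcC$ is generated by a self-dual object $X$. Suppose also that the spaces $\Hom(\one,X^{\otimes n})$ are direct sums, over set partitions, of products of subspaces attached to the blocks. Then $G$ is trivial. Indeed, let $e$ project $X^{\otimes j}$ onto a simple Schur-finite summand $E\not\cong\one$. It does not factor through a sum of copies of $\one$, so it involves a partition with a block that meets both the source and the target. The morphisms $\sigma e^{\otimes n}$, $\sigma\in S_n$, are then linearly independent, since each involves a partition absent from the others. This contradicts the exponential bound on $\dim\End(E^{\otimes n})$.

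\section{Examples and growth}

\subsection{Thin flat surfaces}

We use the notation of~\cite{KQR}. The series $Z_\alpha=\sum\alpha_{\ell,g}T_1^\ell T_2^g$ records the values of $\alpha$ on connected surfaces of genus $g$ with $\ell+1$ boundary circles, and $A_\alpha(n)$ is the state space of $n$ intervals. Let $P(n)$ be the connected part of a family of $n$ intervals.

Theorem~\ref{thm_states} applies to every recognizable series. It identifies the algebra $\bigoplus_nA_\alpha(n)$ with the $G$-invariants of the free twisted commutative algebra on the representations $P(n)$. If $G$ is trivial, then
\begin{equation*}
\sum_{n\ge0}\dim A_\alpha(n)\frac{x^n}{n!}=\exp\Big(\sum_{n\ge1}\dim P(n)\frac{x^n}{n!}\Big).
\end{equation*}
By the remark above, this is the case whenever the skein category has no nonzero negligible morphisms. The theorem applies equally to the versions of~\cite{KQR} with closed components and with colored side boundaries.

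\vspace{0.07in}

\emph{Example:} For $Z_\alpha=t/((1-T_1)(1-T_2))$ every connected surface evaluates to $t$. A state then depends only on the partition of the intervals into components, and $\mcC_\alpha$ is the gligible quotient of Deligne's category $\Rep(S_t)$, see~\cite{D2}. If $t$ is not a non-negative integer, $G$ is trivial and $P(n)=\kk$ for all $n$. If $t$ is a positive integer, then $G=S_t$, $P(1)=\kk^t$ and $P(n)=0$ for $n>1$.

\vspace{0.07in}

\emph{Example:} For $Z_\alpha=s/((1-sT_1)(1-T_2))$ every boundary circle contributes $s$. Up to a scalar, a state depends only on the permutation of the intervals traced by the side boundary. The interval becomes the object $V\otimes V^*$ in the gligible quotient of $\Rep(GL_s)$. If $s\notin\Z$, then $A_\alpha(n)=\kk[S_n]$ and $G$ is trivial. The space $P(n)$ has a basis of disks, one for each cyclic order on the $n$ intervals. If $s$ is a positive integer, then $G=PGL_s$, $P(1)=\mathrm{Mat}_s(\kk)$ and $P(n)=0$ for $n>1$. In this case the identities between traces of $s\times s$ matrices are absorbed into the operation of taking $G$-invariants.

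\subsection{Growth of state spaces}\label{subsec_growth}

For a nonzero object $X$ of a gligible category put $d_n=\dim\End(X^{\otimes n})$. For the interval in a theory of thin flat surfaces, $d_n=\dim A_\alpha(2n)$. For a multiplicative graph parameter with finite-rank edge-connection matrices, as in~\cite{Sch,Wh}, it is the rank of the matrix for fragments with $2n$ open ends.

\begin{prop}\label{prop_growth}
Exactly one of the following holds.
\begin{enumerate}
\item There are an integer $r\ge1$ and constants $c,C>0$ such that, for all $n$,
\begin{equation*}
c^n\,(n!)^{2-2/r}\ \le\ d_n\ \le\ C^n\,(n!)^{2-2/r}.
\end{equation*}
\item $\liminf_{n\to\infty}\log d_n/\log n!\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P(a,b)$ be the connected part of the family consisting of $a$ copies of $X$ and $b$ copies of $X^*$. These objects are not all zero, since $(X\otimes X^*)^{\fin}\ne0$. Let $r\le\infty$ be the supremum of $a+b$ over all nonzero $P(a,b)$.

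Suppose that $P(a,b)\ne0$ and put $s=a+b$. Arrange the factors of $X^{\otimes aj}\otimes(X^*)^{\otimes bj}$ in $s$ rows of length $j$. There are $(j!)^{s-1}$ partitions whose blocks meet each row once. By Corollary~\ref{cor_partitions}, this object contains that many copies of $P(a,b)^{\otimes j}\neq 0$. Its endomorphism algebra has dimension $d_{sj}$, so
\begin{equation*}
d_{sj}\ge(j!)^{2s-2}.
\end{equation*}
The sequence $d_n$ is non-decreasing by Lemma~\ref{lem_basic}(1), and $(j!)^s\ge s^{-sj}(sj)!$. Hence $d_n\ge c^n(n!)^{2-2/s}$ for some $c>0$. This gives (2) if $r=\infty$, and the lower bound in (1) otherwise.

Let $r$ be finite, and let $C_0\ge1$ bound the dimensions of the spaces $\Phi(P(a,b))$. Corollary~\ref{cor_partitions} gives $d_n\le C_0^{2n}\,p_r(2n)$, where $p_r(q)$ counts the partitions of a $q$-element set into blocks of size at most $r$. The exponential generating function of $p_r$ is $\exp(x+\dots+x^r/r!)$. Evaluating it at $x=q^{1/r}$ gives $p_r(q)\le q!\,e^{rq}q^{-q/r}$, and the upper bound follows.
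\end{proof}

The case $r=1$ occurs exactly when $X$ is Schur-finite. The category $\Rep(S_t)$, for $t$ not a non-negative integer, gives equality in (2).

\begin{prop}
Every integer $r\ge2$ occurs in Proposition~\ref{prop_growth}.
\end{prop}

\begin{proof}
Let $\mcB$ be the category of oriented one-dimensional cobordisms with $r$-valent vertices allowed. Each vertex is a source or a sink, and the edges at a vertex are not ordered. Let $X$ be the positively oriented point. Define $\alpha$ to be $1$ on the theta graph, which has one source, one sink and $r$ edges, and $0$ on all other connected closed graphs, including the circle.

A graph with a component that has three or more vertices is negligible. A component with two vertices and some legs has $s$ incoming and $s$ outgoing legs, with $1\le s<r$. Denote it by $e_s\in\End(X^{\otimes s})$. In $\mcC_\alpha$ we have
\begin{equation*}
e_s=\sum_{\tau\in S_s}\tau\circ e_1^{\otimes s}.
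\end{equation*}
Indeed, both sides vanish in any closure that joins one of their legs to a further vertex. Any other closure is given by a permutation $\sigma$, together with closed components that contribute the same factor to both sides. For this permutation the left side evaluates to $1$. On the right only the term $\tau=\sigma^{-1}$ survives, and it also evaluates to $1$.

So the state spaces are spanned by disjoint unions of arcs, copies of $e_1$ and single vertices. Thus $\alpha$ is recognizable and $d_n\le 2^n p_r(2n)$.

Now pair a union of $j$ sources with a union of $j$ sinks along $rj$ points. The result is $1$ if the two graphs define the same partition of the points, and $0$ otherwise. Hence $X^{\otimes rj}$ contains at least $(j!)^{r-1}$ copies of $\one$, and $d_{rj}\ge(j!)^{2r-2}$.
\end{proof}

In these examples $e_1$ has square zero and trace one. The categories are therefore not semisimple, and they admit no tensor functor to an abelian symmetric tensor category. Their state spaces nevertheless factorize as in (\ref{eq_main}).

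\end{document}
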